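\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\e}{\mathrm e}

\title{Sharper bounds for the Erd\H{o}s--Szemer\'edi sunflower problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu_k$ be the exponential growth rate of the largest family of subsets of $[n]$ with no $k$-sunflower. Buci\'c, He and Lee recently proved the Erd\H{o}s--Szemer\'edi conjecture by showing that $\mu_k\le 2-1/(16k^3)$. We prove that, for every $k\ge3$,
\[
2-\frac{3.53}{k-1}\ \le\ \mu_k\ \le\ 2-\frac{2}{\e k^2}.
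\]
The precise form of our upper bound improves the best known base for every $k\ge3$. In particular it gives $\mu_3<1.8505$, improving the Naslund--Sawin bound $3/2^{2/3}=1.8898\ldots$. The lower bound removes a factor $\log\log k$ from a 1997 result of Deuber, Erd\H{o}s, Gunderson, Kostochka and Meyer. For sunflower-free subsets of $[D]^n$, we lower the exponent of $D$ from $1-1/(k-1)$ to $1-2/k$.
\end{abstract}

\section{Introduction}

Throughout, $k\ge3$ is an integer and all sets are finite. A \emph{$k$-sunflower} consists of $k$ distinct sets $X_1,\dots,X_k$ whose pairwise intersections all equal the same set $K$. The sets $X_i\setminus K$ are its \emph{petals}. Equivalently, the $X_i$ are distinct and every element lies in none, exactly one, or all of them. Let $F_k(n)$ be the maximum size of a $k$-sunflower-free family of subsets of $[n]$, and let
\[
\mu_k=\limsup_{n\to\infty}F_k(n)^{1/n}.
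\]
Erd\H{o}s and Szemer\'edi~\cite{ES} conjectured that $\mu_k<2$ for every $k$.

In the vector version of the problem, due to Alon, Shpilka and Umans~\cite{ASU}, a $k$-sunflower consists of $k$ distinct vectors whose entries in each coordinate are all equal or pairwise distinct. Let $V_k(D,n)$ be the maximum size of a $k$-sunflower-free subset of $[D]^n$.

\subsection{Previous results}

To our knowledge, the best previous bounds are the following.

\begin{itemize}
\item For $k=3$, Naslund and Sawin~\cite{NS} proved $\mu_3\le 3/2^{2/3}=1.8898\ldots$. They used Tao's slice-rank formulation~\cite{Tao} of the method of Croot--Lev--Pach~\cite{CLP} and Ellenberg--Gijswijt~\cite{EG}. Ahmadi and Norouzi~\cite{AN} recently improved the polynomial factor, obtaining $F_3(n)=O\bigl(n^{1/6}(3/2^{2/3})^n\bigr)$.

\item For $k\ge4$, the conjecture was proved in October 2026 by Buci\'c, He and Lee~\cite{BHL}. They showed that, for all $k\ge3$,
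\begin{equation}\label{eq:BHL}
F_k(n)\le 3\Bigl(2-\frac1{16k^3}\Bigr)^n
\qquad\text{and}\qquad
V_k(D,n)\le\Bigl((4k^2)^{1/(k-1)}D^{1-1/(k-1)}\Bigr)^n .
\end{equation}

\item Deuber, Erd\H{o}s, Gunderson, Kostochka and Meyer~\cite{DEGKM} gave constructions showing that $\mu_3\ge1.551$ and that $\mu_k\ge 2-O(\log\log k)/k$ for large $k$.
\end{itemize}

\subsection{New results}

Define
\[
\gamma_k=\frac2k\Bigl(1-\frac2k\Bigr)^{(k-2)/2},
\qquad
\rho_k=(1-\gamma_k)^{1/k}.
\]
With $\lambda=(k-2)/2$ we have $\gamma_k=\frac2k(1+1/\lambda)^{-\lambda}$. Since $(1+1/\lambda)^{\lambda}$ increases to $\e$, it follows that
\begin{equation}\label{eq:constants}
\frac{2}{\e k}<\gamma_k\le\gamma_3=\frac{2}{3\sqrt3}<\frac25,
\qquad
0.85<\rho_3\le\rho_k\le1-\frac{\gamma_k}{k}<1-\frac{2}{\e k^2}.
\end{equation}

\begin{thm}\label{thm:main}
For all $k\ge3$ and $n\ge1$,
\[
F_k(n)\ \le\ 4k\,(1+\rho_k)^n\ \le\ 4k\Bigl(2-\frac{2}{\e k^2}\Bigr)^n .
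\]
In particular, $\mu_3\le 1+\bigl(1-\frac{2}{3\sqrt3}\bigr)^{1/3}<1.8505$ and $\mu_4\le1+(3/4)^{1/4}<1.9307$.
\end{thm}

Thus the saving in the base grows from order $k^{-3}$ to order $k^{-2}$, and the best known base improves for every $k\ge3$. The first few values, rounded up, are as follows.

\begin{center}
\begin{tabular}{lcccc}
\toprule
$k$ & 3 & 4 & 5 & 6\\
\midrule
previous upper bound on $\mu_k$ \cite{NS,BHL} & 1.8899 & 1.9991 & 1.9995 & 1.9998\\
Theorem~\ref{thm:main} & 1.8505 & 1.9307 & 1.9598 & 1.9737\\
\bottomrule
\end{tabular}
\end{center}

We also remove the factor $\log\log k$ from the lower bound.

\begin{thm}\label{thm:lower}
For all $k\ge3$ and $n\ge1$,
\[
F_k(n)\ge\binom{n}{\lceil n/2\rceil}(1+\sqrt2)^{-2\lceil n/(k-1)\rceil}.
\]
Consequently $\mu_k\ge 2(1+\sqrt2)^{-2/(k-1)}\ge 2-3.53/(k-1)$.
\end{thm}

The proof of Theorem~\ref{thm:main} also yields an inequality that does not involve the size of the ground set. For a family $\cH$, let $\partial_r\cH$ be the family of $r$-sets contained in some member of $\cH$.

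\begin{thm}\label{thm:shadow}
Let $\cH$ be a $k$-sunflower-free family of $w$-sets, where $w\ge1$, and let $r=\lfloor(k-2)w/k\rfloor$. Then
\[
|\cH|\le k^{\,w-r+1}\,|\partial_r\cH| .
\]
\end{thm}

\begin{cor}\label{cor:vector}
For all $k\ge3$ and $D,n\ge1$,
\[
V_k(D,n)\le\Bigl((k/\gamma_k)^{2/k}D^{1-2/k}\Bigr)^n\le\Bigl((\e k^2/2)^{2/k}D^{1-2/k}\Bigr)^n .
\]
In particular, $V_3(D,n)\le(3.94\,D^{1/3})^n$.
\end{cor}

This improves the vector bound in \eqref{eq:BHL} whenever that bound is nontrivial, that is, whenever $D>4k^2$. For $k=3$, the earlier exponents of $D$ were $2/3$ in~\cite{NS} and $1/2$ in~\cite{BHL}.

\subsection{The method}

The natural polynomial for detecting sunflowers among indicator vectors $x_1,\dots,x_k$ is
\[
\prod_{u}\ \prod_{j=2}^{k-1}(x_{1,u}+\dots+x_{k,u}-j).
\]
For $k=3$ this is, up to sign, the polynomial of Naslund and Sawin. If $u$ ranges over the whole ground set and $k\ge4$, its degree is too large to be useful. Indeed, Karingula and Lovett~\cite{KL} showed that for $k\ge4$ every tensor supported exactly on the sunflower relation has full slice rank.

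Our new idea is to let $u$ range only over one member $A$ of the family. Outside $A$ we obtain the sunflower condition at no cost in degree: we choose disjoint random sets $W_1,\dots,W_k$ and look for the $i$th set of the sunflower inside $A\cup W_i$. The linear algebra is then done separately in $k$ subfamilies, whose only common member is $A$. No reduction to the vector problem is needed.

The other ingredients are known. Summing a polynomial against functions that annihilate its low-degree factors is the mechanism of~\cite{Tao} and of~\cite[Lemma~3]{BHL}. Inclusion vectors are the classical tool of Ray-Chaudhuri--Wilson~\cite{RW} and Frankl--Wilson~\cite{FW}. Seeking each petal in its own random color class is the approach of Alweiss, Lovett, Wu and Zhang~\cite{ALWZ}, and averaging over links goes back to~\cite{ES}. All proofs below are self-contained.

\section{The key proposition}

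For a family $\cH$ and a set $B$, write $\cH[B]=\{X\in\cH: X\subseteq B\}$.

Let $\cH$ be a family of $w$-sets and let $0\le r\le w$. For $X\in\cH$, let $v_X\in\QQ^{\partial_r\cH}$ be the vector whose coordinate indexed by $R$ is $1$ if $R\subseteq X$ and $0$ otherwise. We say that $A\in\cH$ is \emph{$r$-isolated in $\cH$} if $v_A$ is not in the linear span of $\{v_X:X\in\cH,\ X\ne A\}$.

\begin{lem}\label{lem:isolated}
Let $\cH$ be a family of $w$-sets and let $0\le r\le w$.
\begin{enumerate}
\item[(a)] At most $|\partial_r\cH|$ members of $\cH$ are $r$-isolated in $\cH$.
\item[(b)] If $A\in\cH$ is not $r$-isolated in $\cH$, then there is a function $h:\cH\to\QQ$ with $h(A)=1$ and
\begin{equation}\label{eq:null}
\sum_{X\in\cH:\ X\supseteq T}h(X)=0\qquad\text{for every set $T$ with }|T|\le r .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(a) The vectors of the $r$-isolated members are linearly independent, and they lie in a space of dimension $|\partial_r\cH|$.

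(b) There is a relation $\sum_{X\in\cH}h(X)v_X=0$ with $h(A)=1$. This gives \eqref{eq:null} for $T\in\partial_r\cH$, and for any other $r$-set $T$ the sum is empty. If $|T|=j<r$, then
\[
\binom{w-j}{r-j}\sum_{X\supseteq T}h(X)
=\sum_{R\in\partial_r\cH:\ R\supseteq T}\ \sum_{X\supseteq R}h(X)=0,
\]
and the binomial coefficient is nonzero.
\end{proof}

\begin{prop}\label{prop:key}
Let $\cH$ be a $k$-sunflower-free family of $w$-sets, where $w\ge1$, and let $r=\lfloor(k-2)w/k\rfloor$. Let $A\in\cH$, and let $W_1,\dots,W_k$ be pairwise disjoint sets. Then $A$ is $r$-isolated in $\cH[A\cup W_i]$ for at least one $i\in[k]$.
\end{prop}

\begin{proof}
Suppose not, and put $\cH_i=\cH[A\cup W_i]$. For each $i$, let $h_i:\cH_i\to\QQ$ be the function given by Lemma~\ref{lem:isolated}(b). For $(X_1,\dots,X_k)\in\cH_1\times\dots\times\cH_k$, define
\[
Q(X_1,\dots,X_k)=\prod_{u\in A}\ \prod_{j=2}^{k-1}\bigl(\mathbf 1[u\in X_1]+\dots+\mathbf 1[u\in X_k]-j\bigr).
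\]
This is a polynomial of degree $(k-2)w$ in the indicators $\mathbf 1[u\in X_i]$. Hence $Q$ is a linear combination of functions
\[
\prod_{i=1}^k\mathbf 1[T_i\subseteq X_i],
\qquad\text{where } T_1,\dots,T_k\subseteq A\text{ and }\sum_{i=1}^k|T_i|\le(k-2)w .
\]
In each such function some $T_i$ has size at most $r$. So, by \eqref{eq:null},
\[
\sum_{X_1,\dots,X_k}\ \prod_{i=1}^k h_i(X_i)\mathbf 1[T_i\subseteq X_i]
=\prod_{i=1}^k\Bigl(\sum_{X\in\cH_i:\ X\supseteq T_i}h_i(X)\Bigr)=0 .
\]
By linearity,
\[
\sum_{X_1,\dots,X_k}Q(X_1,\dots,X_k)\prod_{i=1}^kh_i(X_i)=0 .
\]
The tuple $(A,\dots,A)$ contributes $((k-2)!)^w\ne0$ to this sum. Therefore some other tuple $(X_1,\dots,X_k)\in\cH_1\times\dots\times\cH_k$ has $Q(X_1,\dots,X_k)\ne0$.

By the definition of $Q$, each element of $A$ lies in $0$, $1$ or $k$ of the sets $X_1,\dots,X_k$. Each element outside $A$ lies in at most one of them, because $X_i\setminus A\subseteq W_i$. Thus there is a set $K\subseteq A$ with $X_i\cap X_j=K$ for all $i\ne j$.

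If $X_i=X_j$ for some $i\ne j$, then $|K|=w$, so $K=A$ and all the sets equal $A$. We excluded that tuple. Hence $X_1,\dots,X_k$ are distinct and form a $k$-sunflower in $\cH$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Averaging Proposition~\ref{prop:key} bounds the density of a sunflower-free family in one layer.

\begin{lem}\label{lem:layer}
Let $\cF\subseteq\binom{[n]}{s}$ be $k$-sunflower-free. Let $w,m$ be integers with $1\le w\le s$ and $0\le m\le(n-s)/k$, and let $r=\lfloor(k-2)w/k\rfloor$. Then
\[
\frac{|\cF|}{\binom ns}\le k\,\frac{\binom{m+w}{r}}{\binom{m+w}{w}} .
\]
\end{lem}

\begin{proof}
Choose uniformly at random a tuple $(C,A,W_1,\dots,W_k)$ of pairwise disjoint subsets of $[n]$ with
\[
|C|=s-w,\qquad |A|=w,\qquad |W_1|=\dots=|W_k|=m .
\]
This is possible since $s+km\le n$. The link $\cH_C=\{X\setminus C: X\in\cF,\ C\subseteq X\}$ is a $k$-sunflower-free family of $w$-sets. As $C\cup A$ is a uniformly random $s$-set,
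\[
\Pr(A\in\cH_C)=|\cF|\Big/\binom ns .
\]
Let $E_i$ be the event that $A$ belongs to $\cH_C$ and is $r$-isolated in $\cH_C[A\cup W_i]$. By Proposition~\ref{prop:key},
\[
\Pr(A\in\cH_C)\le\sum_{i=1}^k\Pr(E_i).
\]

Fix $i$, and condition on $C$ and on the set $B=A\cup W_i$. The family $\cH_C[B]$ is now fixed, while $A$ is a uniformly random $w$-subset of $B$. Since $|B|=m+w$, Lemma~\ref{lem:isolated}(a) shows that $\cH_C[B]$ has at most $\binom{m+w}{r}$ members that are $r$-isolated in it. Hence $\Pr(E_i)\le\binom{m+w}{r}/\binom{m+w}{w}$.
\end{proof}

We next choose $w$ to make this ratio small.

\begin{lem}\label{lem:choice}
For every integer $m\ge0$ there is an integer $w$ with $1\le w\le km/3+1$ such that, with $r=\lfloor(k-2)w/k\rfloor$,
\[
\frac{\binom{m+w}{r}}{\binom{m+w}{w}}\le3(1-\gamma_k)^{m+1}.
\]
\end{lem}

\begin{proof}
Write $\gamma=\gamma_k$ and $\lambda=(k-2)/2$, so that $\gamma=\lambda^\lambda/(\lambda+1)^{\lambda+1}$. If $m=0$, take $w=1$; the ratio is then $1\le3(1-\gamma)$. Now let $m\ge1$, and put
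\[
t=\frac{\gamma m}{1-\gamma},\qquad d=\lfloor t\rfloor+1,\qquad w=\Bigl\lfloor\frac{k(d-1)}2\Bigr\rfloor+1 .
\]
Since $\gamma<2/5$, we have $t\le2m/3$, and so $w\le kt/2+1\le km/3+1$. Also
\[
\frac{k(d-1)}2<w\le\frac{k(d-1)}2+1\le\frac{kd}2 .
\]
Thus $\lceil2w/k\rceil=d$, and $r=w-d\le\lambda(d-1)\le\lambda t$. It follows that
\begin{equation}\label{eq:ratio}
\frac{\binom{m+w}{r}}{\binom{m+w}{w}}
=\prod_{j=1}^d\frac{r+j}{m+j}
\le\exp\Bigl(\sum_{j=1}^d\phi(j)\Bigr),
\qquad\text{where }\ \phi(u)=\ln\frac{\lambda t+u}{m+u}.
\end{equation}

From $(\lambda+1)\gamma<1$ we get $0<\lambda t<m$. So $\phi$ is negative, increasing and concave on $[0,\infty)$. Using in turn monotonicity, negativity together with $d>t$, and concavity, we obtain
\[
\sum_{j=1}^d\phi(j)
\le\int_0^d\phi(u+1)\,du
\le\int_0^t\phi(u+1)\,du
\le\int_0^t\bigl(\phi(u)+\phi'(u)\bigr)\,du .
\]
Since $t/(m+t)=\gamma$ and $m/(m+t)=1-\gamma$, we have
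\begin{align*}
\int_0^t\phi(u)\,du
&=(\lambda+1)t\ln\bigl((\lambda+1)t\bigr)-\lambda t\ln(\lambda t)-(m+t)\ln(m+t)+m\ln m\\
&=t\ln\frac{t}{\gamma(m+t)}+m\ln\frac{m}{m+t}
=m\ln(1-\gamma)
\end{align*}
and
\[
\int_0^t\phi'(u)\,du=\ln\Bigl(\frac{\lambda+1}{\lambda}\cdot\frac{m}{m+t}\Bigr)
=\ln\frac{k(1-\gamma)}{k-2}\le\ln\bigl(3(1-\gamma)\bigr).
\]
Substituting these into \eqref{eq:ratio} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cF\subseteq2^{[n]}$ be $k$-sunflower-free, and let $\cF_s=\cF\cap\binom{[n]}s$.

Suppose that $(n+3)/4\le s\le n$. Put $m=\lfloor(n-s)/k\rfloor$ and take $w$ from Lemma~\ref{lem:choice}. Then $w\le(n-s)/3+1\le s$, so Lemma~\ref{lem:layer} applies. As $m+1\ge(n-s)/k$, it gives
\[
|\cF_s|\le3k(1-\gamma_k)^{m+1}\binom ns\le3k\,\rho_k^{\,n-s}\binom ns .
\]
By the binomial theorem, these layers contribute at most $3k(1+\rho_k)^n$ in total.

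The remaining layers contribute at most
\[
\sum_{s<(n+3)/4}\binom ns
\le3^{(n+3)/4}\sum_{s=0}^n\binom ns3^{-s}
=3^{3/4}\Bigl(\frac4{3^{3/4}}\Bigr)^n
\le3\cdot1.76^n\le k(1+\rho_k)^n .
\]
Hence $|\cF|\le4k(1+\rho_k)^n$. The second inequality in the theorem follows from \eqref{eq:constants}.
\end{proof}

\section{Shadows and vectors}

\begin{proof}[Proof of Theorem~\ref{thm:shadow}]
Color the elements of the ground set independently and uniformly with $k$ colors, and let $W_1,\dots,W_k$ be the color classes. Fix $A\in\cH$. By Proposition~\ref{prop:key} and symmetry, $A$ is $r$-isolated in $\cH[A\cup W_1]$ with probability at least $1/k$. This event depends only on the colors outside $A$. It is therefore independent of the event $A\subseteq W_1$, which has probability $k^{-w}$. When both events occur, $A$ is an $r$-isolated member of $\cH[W_1]$.

So the expected number of $r$-isolated members of $\cH[W_1]$ is at least $k^{-w-1}|\cH|$. By Lemma~\ref{lem:isolated}(a), it is at most
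\[
\mathbb E\,\bigl|\{R\in\partial_r\cH:R\subseteq W_1\}\bigr|=k^{-r}|\partial_r\cH| .
\]
Comparing the two bounds proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vector}]
Let $V\subseteq[D]^n$ be $k$-sunflower-free. Every Cartesian power of $V$ is also $k$-sunflower-free. Indeed, a sunflower in a power has pairwise distinct entries in some coordinate, and its projection to the factor containing that coordinate would be a sunflower in $V$.

Let $t\ge1$ be an integer, and put $w=ktn$, $d=2tn$ and $r=w-d=(k-2)w/k$. Identify $x\in[D]^w$ with the $w$-set $\{(j,x_j):j\in[w]\}$. Under this identification the two notions of sunflower agree. So $V^{kt}$ becomes a $k$-sunflower-free family $\cH$ of $w$-sets with $|\partial_r\cH|\le\binom wdD^{w-d}$. Moreover,
\[
\binom wd\gamma_k^{\,d}=\binom wd\Bigl(\frac2k\Bigr)^d\Bigl(1-\frac2k\Bigr)^{w-d}\le1 .
\]
Theorem~\ref{thm:shadow} now gives
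\[
|V|^{kt}\le k\,(k/\gamma_k)^{2tn}D^{(k-2)tn}.
\]
Taking $kt$-th roots and letting $t\to\infty$ proves the first inequality. The second follows from \eqref{eq:constants}. Finally, $(3/\gamma_3)^{2/3}=(9\sqrt3/2)^{2/3}<3.94$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}

A standard way to avoid sunflowers is to split $[n]$ into blocks of size less than $k$ and to fix the number of elements in each block. This loses a factor of order $\sqrt k$ per block. We only require the vector of block counts to lie in a code for the $\ell_1$ metric, which loses a constant factor per block. The code comes from the usual Gilbert--Varshamov greedy argument.

Put $s=\lceil n/2\rceil$ and $q=\lceil n/(k-1)\rceil$. Partition $[n]$ into blocks $I_1,\dots,I_q$, each of size at most $k-1$. The \emph{profile} of $X\subseteq[n]$ is
\[
\pi(X)=\bigl(|X\cap I_1|,\dots,|X\cap I_q|\bigr)\in\ZZ^q .
\]
Let $L$ be the number of $z\in\ZZ^q$ with $\|z\|_1\le q$. Taking $\theta=\sqrt2-1$, we have
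\[
L\le\theta^{-q}\sum_{z\in\ZZ^q}\theta^{\|z\|_1}
=\Bigl(\frac{1+\theta}{\theta(1-\theta)}\Bigr)^q=(1+\sqrt2)^{2q}.
\]
Join two distinct profiles if their $\ell_1$-distance is at most $q$. This graph has maximum degree at most $L-1$, so it has a proper coloring with $L$ colors. Give each $s$-subset of $[n]$ the color of its profile, and let $\cF$ be a largest color class. Then $|\cF|\ge\binom ns/L$.

Suppose that $X_1,\dots,X_k\in\cF$ form a sunflower. Its petals $P_1,\dots,P_k$ are pairwise disjoint and have a common size $p\ge1$. The union of the $X_i$ has size $s+(k-1)p\le n$, so $2p\le n/(k-1)\le q$. Hence, for all $i,j$,
\[
\|\pi(X_i)-\pi(X_j)\|_1=\|\pi(P_i)-\pi(P_j)\|_1\le2p\le q .
\]
The profiles $\pi(X_i)$ have the same color, so they must all be equal. Therefore $\pi(P_1)=\dots=\pi(P_k)\ne0$, and some block meets all $k$ petals. This is impossible, since the petals are disjoint and the block has at most $k-1$ elements.

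Thus $\cF$ is $k$-sunflower-free, which proves the bound on $F_k(n)$. Taking $n$th roots and using $\e^{-x}\ge1-x$ gives
\[
\mu_k\ge2(1+\sqrt2)^{-2/(k-1)}\ge2-\frac{4\ln(1+\sqrt2)}{k-1}\ge2-\frac{3.53}{k-1}.
\]
This completes the proof. \qed

\section{The remaining gap}

Theorems~\ref{thm:main} and~\ref{thm:lower} place $2-\mu_k$ between orders $k^{-2}$ and $k^{-1}$. We do not determine the true order.

Theorem~\ref{thm:lower} is sharp up to the constant if a well-known strong form of the Erd\H{o}s--Rado conjecture~\cite{ER} holds. This form asserts that every $k$-sunflower-free family of $w$-sets has at most $(Ck)^w$ members, for an absolute constant $C\ge1$. Assume it, and let $n$ be large, $n/3\le s\le2n/3$ and $w=\lfloor n/(3\e Ck)\rfloor$. Averaging over the links of $(s-w)$-sets shows that a $k$-sunflower-free subfamily of $\binom{[n]}s$ has density at most
\[
(Ck)^w\Big/\binom{n-s+w}{w}\le\Bigl(\frac{3Ckw}{n}\Bigr)^w\le\e^{-w}.
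\]
The other layers contain at most $2\cdot1.89^n$ sets. Together with Theorem~\ref{thm:lower}, the conjecture would therefore give $2-\mu_k=\Theta(1/k)$.

\end{document}
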